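\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ct}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\begin{document}

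\title{Kn\"orrer periodicity characterizes hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a commutative complete local $\C$-algebra is a hypersurface if and only if its singularity category is realized by complete local algebras of arbitrarily large Krull dimension. The algebras need not be Gorenstein, Cohen--Macaulay or isolated singularities, and no dg enhancement is used. The main step is an explicit bound for the embedding dimension of any local algebra that is not a complete intersection. For isolated singularities that are not hypersurfaces, we show that the singularity category also bounds the multiplicity.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The singularity category $D_{sg}(R)=D^b(\operatorname{mod} R)/K^b(\operatorname{proj} R)$ of Buchweitz \cite{Buc} records the part of the homological algebra of $R$ that survives in high syzygies. A basic problem is to decide how much of a commutative ring it remembers. In this paper, a \emph{local algebra} is a commutative excellent local $\C$-algebra with residue field $k=\C$. Complete Noetherian local $\C$-algebras with this residue field are examples. Equivalences are $\C$-linear triangle equivalences.

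For hypersurfaces, the category gives no bound on the Krull dimension. Indeed, Kn\"orrer's theorem \cite{Kn} provides equivalences
\begin{align}\label{E:Knoerrer}
D_{sg}(Q/(f))\cong D_{sg}(Q\llbracket u,v\rrbracket/(f-uv)),\qquad 0\neq f\in Q=\C\llbracket x_1,\dots,x_n\rrbracket,
\end{align}
and these can be iterated indefinitely.

The dimension can also jump for rings that are not hypersurfaces. Yang found singular equivalences between the surface singularities $\frac1n(1,1)$ and Artinian rings, cf.~\cite{Kaw,KK}. Kalck \cite{K1} discovered that one of them continues into dimension three:
\begin{align}\label{E:Kalck}
D_{sg}\left(\frac{\C[z_1,z_2,z_3]}{(z_1,z_2,z_3)^2}\right)\cong
D_{sg}\left(\C\llbracket y_1,y_2\rrbracket^{\frac14(1,1)}\right)\cong
D_{sg}\left(\C\llbracket x_1,x_2,x_3\rrbracket^{\frac12(1,1,1)}\right),
\end{align}
see also the appendix of \cite{KP}. This raises the question whether \eqref{E:Kalck}, or any other singular equivalence, is the beginning of a second periodicity phenomenon.

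For Gorenstein isolated singularities the answer is negative, as Kalck showed using Serre functors \cite{K2}. This method does not apply to the rings in \eqref{E:Kalck}, since singularity categories of non-Gorenstein local algebras are Hom-infinite \cite{AV}. We are not aware of an earlier bound on the dimension of the rings singularly equivalent to a given non-Gorenstein ring. Our main result answers the question in general.

\begin{thm}\label{T:Main}
For a complete local algebra $R$, the following are equivalent.
\begin{itemize}
\item[(a)] $R$ is a hypersurface.
\item[(b)] There are complete local algebras $S$ of arbitrarily large Krull dimension with $D_{sg}(S)\cong D_{sg}(R)$.
\item[(c)] There are complete local algebras $S$ of arbitrarily large embedding dimension with $D_{sg}(S)\cong D_{sg}(R)$.
\end{itemize}
\end{thm}

We deduce this from an inequality for a single ring. Write $\dim\ct$ for the Rouquier dimension \cite{Rou} of a triangulated category. Write $\beta_i(X)=\dim_k\Tor_i^S(X,k)$ for the Betti numbers over a local algebra $S$, and $\curv S=\limsup_i\beta_i(k)^{1/i}$ for the \emph{curvature} of its residue field \cite{Avr}.

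\begin{thm}\label{T:Bound}
Let $S$ be a local algebra that is not a complete intersection. Set $r=\dim D_{sg}(S)$ and $\gamma=\curv S$. Then
\begin{align}\label{E:Bound}
\edim S\le\exp\left(2^{35}(r+2)^4\gamma^8\right).
\end{align}
\end{thm}

For isolated singularities, the same methods control more than the dimension.

\begin{thm}\label{T:Mult}
Let $R$ be a complete local algebra with an isolated singularity that is not a hypersurface. The complete local algebras $S$ with an isolated singularity and $D_{sg}(S)\cong D_{sg}(R)$ have bounded embedding dimension and bounded multiplicity. The Cohen--Macaulay algebras among them have only finitely many Hilbert functions.
\end{thm}

\begin{rem}
(1) Neither $r$ nor $\gamma$ can be omitted from \eqref{E:Bound}. The algebra $\C[z_1,\dots,z_n]/(z_1,\dots,z_n)^2$ has $r=0$ for every $n$, and tensoring it with Artinian complete intersections does not change $\gamma$. We make no claim that the size of the bound is close to optimal.

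\noindent
(2) On the way, we obtain a lower bound for $\dim D_{sg}(S)$ in terms of Koszul homology, valid for every local algebra (Theorem \ref{T:Products}). Up to constants, it extends the bound of Bergh, Iyengar, Krause \& Oppermann \cite{BIKO} for complete intersections.

\noindent
(3) Let $X$ be a complex quasi-projective variety with isolated singularities. Then the quasi-projective varieties $Y$ with $D_{sg}(Y)\cong D_{sg}(X)$ that are not local complete intersections have bounded dimension. Indeed, by \cite{Orl}, the idempotent completion of $D_{sg}(X)$ is that of a finite sum of singularity categories of complete local algebras. So it contains an object $G$ as in Lemma \ref{L:Generator}, and $G\oplus G[1]$ is such an object in $D_{sg}(X)$. Now apply Lemma \ref{L:Invariance} to the localizations $D_{sg}(Y)\to D_{sg}(\mathcal O_{Y,y})$ at closed points and use Theorem \ref{T:Bound}.
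\end{rem}

\subsection{Strategy of proof}
Both $r$ and $\gamma$ are bounded by the category $D_{sg}(S)$, and complete intersections can be treated by Serre duality. So the core is Theorem \ref{T:Bound}. Let $n=\edim S$, let $K$ be the Koszul complex on minimal generators of the maximal ideal, and let $m=\dim_k H_1(K)$ be the number of equations of $S$.

First, we show that $H_1(K)^{4r+8}=0$. For this we deform the differential of $K$ by a very general $1$-cycle. Long products of $1$-cycles then act through perfect objects, so they have traces. A trace computation on a suitable sum of powers of the maximal ideal forces the products to vanish.

Second, if $S$ is not a complete intersection and $n$ is large compared to $r$, then $m\ge n/4$. This is a variant of a theorem of Faltings \cite{Fal}.

Hence $H_1(K)$ is large, but its products of bounded length vanish. The minimal model of $S$ must then have many variables, and we show that this forces $\gamma$ to be large. Here the counting method of F\'elix, Halperin \& Thomas \cite{FHT} and Avramov \cite[Section 8.2]{Avr} falls short by a constant factor. An Euler characteristic estimate closes the gap.

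Sections \ref{S:Traces} and \ref{S:Models} prepare the first and last steps. Theorems \ref{T:Main} and \ref{T:Bound} are proved in Section \ref{S:Proof}, and Theorem \ref{T:Mult} in the appendix.

\section{Preparation: traces and dimensions of singularity categories}\label{S:Traces}
\noindent
Let $(S,\m,k)$ be a local algebra. For an object $G$ of a triangulated category $\ct$, the subcategory $\langle G\rangle_t$ consists of the summands of iterated extensions of $t$ finite sums of shifts of $G$. Then $\dim\ct$ is the least $r\ge0$ with $\ct=\langle G\rangle_{r+1}$ for some $G$. A morphism is \emph{$G$-coghost} if $\Hom(-,G[i])$ annihilates it for all $i$. We use three known facts.
\begin{itemize}
\item[(F1)] If $X\in\langle G\rangle_t$, then $\Hom(-,X)$ annihilates every composite of $t$ $G$-coghosts, cf.~\cite{Rou}.
\item[(F2)] Every object of the singularity category of a Noetherian ring is a shift of a module. For a module $M$, every morphism $X\to M[i]$ comes from a morphism $X\to\Omega^jM[i+j]$ in the derived category, and every endomorphism of $M$ comes from a module endomorphism of $\Omega^jM$, for $j\gg0$, cf.~\cite{KV,Bel}.
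\item[(F3)] For a singular Noetherian local ring with residue field $\kappa$, the maps $\Ext^i(\kappa,\kappa)\to\Hom_{D_{sg}}(\kappa,\kappa[i])$ are injective \cite{Mar}, cf.~also \cite{AV}.
\end{itemize}

\begin{lem}\label{L:Generator}
For a local algebra $R$, the category $\ct=D_{sg}(R)$ has an object $G$ with the following property. There are integers $r\ge0$ and $a,c\ge1$ such that $\ct=\langle G\rangle_{r+1}$ and $G[-a]$ is a summand of an iterated extension of $c$ copies of $G$.
\end{lem}
\begin{proof}
By Iyengar \& Takahashi \cite{IT}, an equicharacteristic excellent local ring has a finitely generated module $G$ and integers $a\geq1$, $r\geq0$ as follows. For every finitely generated $M$, the syzygy $\Omega^{a-1}M$ is a summand of a module with a filtration of length $r+1$ whose subquotients lie in $\operatorname{add}G$. This gives the first claim. Taking $M=\Omega G$ gives the second.
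\end{proof}

\begin{lem}\label{L:Invariance}
Let $\ct$ be a triangulated category with $G,r,a,c$ as in Lemma \ref{L:Generator}. If there is an essentially surjective triangle functor $F\colon\ct\to D_{sg}(S)$, then $\dim D_{sg}(S)\le r$ and $\curv S\le c^{1/a}$.
\end{lem}
\begin{proof}
The first inequality is clear. Objects of $D_{sg}(S)$ have well-defined Betti numbers in large degrees, and these are subadditive on triangles. Hence $\beta_{i+a}(FG)\le c\,\beta_i(FG)$ for $i\gg0$. The objects $X$ with $\limsup\beta_i(X)^{1/i}\le c^{1/a}$ form a thick subcategory. It contains $FG$, and therefore $k$.
\end{proof}

The next lemma adapts the generic point arguments known for derived categories, cf.~\cite{Rou,Opp,Ola}.

\begin{lem}\label{L:Sing}
We have $\dim\Sing S\le\dim D_{sg}(S)+1$.
\end{lem}
\begin{proof}
Let $D_{sg}(S)=\langle G\rangle_{r+1}$ for a module $G$. Let $D=S/\mathfrak p$ with $\mathfrak p\in\Sing S$, and assume $e=\dim D\ge2$. There are countably many non-zero elements $t_\nu\in D$ such that $D$ becomes regular after inverting one of them, and each $\Ext^i_S(D,\Omega^jG)$ becomes free over $D$ after inverting one of them.

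Only countably many primes of height one contain some $t_\nu$. As $\C$ is uncountable, they do not cover the maximal ideal. So there is a prime of height one containing no $t_\nu$. By repeating this, we find a prime $\q$ of height $e-1$ in $D$ containing no $t_\nu$. Let $\kappa$ be its residue field.

The algebra $\Ext^*_{D_\q}(\kappa,\kappa)$ is exterior on classes $\xi_1,\dots,\xi_{e-1}$ of degree one. It embeds into $\Ext^*_{S_\q}(\kappa,\kappa)$, because the dual map of Tor algebras is surjective in degree one and its target is generated in that degree. Since $S_\q$ is singular, (F3) gives $\xi_1\cdots\xi_{e-1}\neq0$ in $D_{sg}(S_\q)$. On the other hand,
\[
\RHom_{S_\q}(\kappa,(\Omega^jG)_\q)\cong\RHom_{D_\q}\big(\kappa,\RHom_S(D,\Omega^jG)_\q\big),
\]
and $\RHom_S(D,\Omega^jG)_\q$ is a sum of shifts of free $D_\q$-modules. The $\xi_i$ annihilate $\Ext^*_{D_\q}(\kappa,D_\q)$, which lives in one degree. By (F2), they are $G_\q$-coghosts in $D_{sg}(S_\q)=\langle G_\q\rangle_{r+1}$. Now (F1) gives $e-1\le r$.
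\end{proof}

We will deform Koszul complexes in a way that preserves only the parity of degrees. Consider the homotopy category of $\Z/2$-graded complexes of arbitrary $S$-modules. Let $\cd$ be its quotient by the localizing subcategory generated by totalizations of short exact sequences. This is Positselski's coderived category \cite{Pos}. Set $\cd_{sg}=\cd/\thick(S)$.

Short exact sequences give triangles in $\cd$. Reducing degrees modulo $2$, by taking direct sums, defines triangle functors $D^b(\operatorname{mod}S)\to\cd$ and $D_{sg}(S)\to\cd_{sg}$. We call a $\Z/2$-graded complex \emph{finite free} if its underlying module is free of finite rank. Tensoring with such a complex is well defined on $\cd$.

\begin{lem}\label{L:Periodic}
Let $M$ be a finitely generated module and let $E\in\cd$.
\begin{enumerate}
\item Morphisms in $\cd$ from a finite free complex, or to a complex of injective modules, are homotopy classes of chain maps. An injective resolution $M\to J$ is an isomorphism in $\cd$.
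\item A morphism of $\cd$ that vanishes in $\cd_{sg}$ factors through a finite free complex.
\item Every morphism $E\to M$ in $\cd_{sg}$ comes from a morphism $E\to\Omega^jM[j]$ in $\cd$, for some $j$.
\item If $D_{sg}(S)=\langle G\rangle_{r+1}$ and $E$ is finitely generated, then $E\in\langle G\rangle_{2r+2}$ in $\cd_{sg}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The corresponding Hom functors on the homotopy category vanish on totalizations of short exact sequences. They send direct sums to sums or products, so they vanish on the localizing subcategory. The cone of $M\to J$ is an increasing union of bounded acyclic complexes. It vanishes in $\cd$ by the telescope exact sequence.

(2) By (1), every object of $\thick(S)$ is a summand of a finite free complex.

(3) The connecting morphisms $\Omega^jM[j]\to\Omega^{j+1}M[j+1]$ induce zero on $\Hom^*_\cd(S,-)$. Hence $\varinjlim_j\Hom_\cd(P,\Omega^jM[j])=0$ for all $P\in\thick(S)$. Given a roof $E\to M'\leftarrow M$ whose second arrow has fibre $P\in\thick(S)$, the morphism $M\to\Omega^jM[j]$ therefore factors through $M'$ for $j\gg0$.

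(4) The complex $E$ is an extension of $E/\ker d$ by $\ker d$. Both have zero differential, so both come from $D_{sg}(S)$.
\end{proof}

Let $K$ be the Koszul complex on a sequence $\mathbf x=(x_i)$ in $S$, viewed as an exterior dg algebra with $de_i=x_i$. For a cycle $z\in K_1$, we have the finite free complex
\[
C_z=(K,\ d+z\cdot).
\]
Multiplication by any cycle of $K$ is a closed endomorphism of $C_z$. The following result is the key to all three theorems.

\begin{prop}\label{P:Trace}
Assume that $\mathbf x$ generates a reduction of $\m$. There is a finitely generated module $U$ with the following property. Let $z\in(\mathbf x)K_1$ be a cycle, and let $\varphi,\varphi'\in K$ be even cycles that act as zero on the object $U\otimes C_z$ of $\cd_{sg}$. Then
\[
\varphi\varphi'w_1w_2=0\quad\text{in } H(K)
\]
for all cycles $w_1,w_2\in\m K$ that are homogeneous of even degree.
\end{prop}
\begin{proof}
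\emph{Step 1: twisted morphisms.} For $1$-cycles $u,v$, the product of $K$ is a chain map $\mu\colon C_v\otimes C_u\to C_{u+v}$. A \emph{twisted morphism} $X\rightsquigarrow Y$ \emph{of type $u$} is a morphism $X\to Y\otimes C_u$ in $\cd$. Twisted morphisms compose associatively by
\[
hg:=(1\otimes\mu)\circ(h\otimes1)\circ g,
\]
and their types add. Ordinary morphisms give twisted morphisms of type $0$. An even cycle $w$ gives twisted endomorphisms $w_X=1_X\otimes w$ of type $0$, which commute with all twisted morphisms.

By Lemma \ref{L:Periodic}(1), twisted morphisms between finite free complexes are homotopy classes of matrices over $K$. So a twisted endomorphism $g$ of type $0$ of such a complex has a supertrace $\tr(g)\in H(K)$. Since $K$ is graded commutative,
\begin{align}\label{E:Cyclic}
\tr(gh)=\tr(hg)
\end{align}
for twisted morphisms of opposite types between finite free complexes. The trace is linear over the even cycles, and $\tr(w_S)=w$.

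\emph{Step 2: the module $U$.} The Rees algebra $S[\m t]$ is finite over $S[\mathbf xt]$, so its Koszul homology on $\mathbf xt$ vanishes in large degrees. In other words, the complexes $\cdots\to\m^{j-1}K_1\to\m^jK_0\to0$ are exact for $j\gg0$, as observed by Serre \cite{Ser}. Hence we can fix $N\geq1$ such that $H(\m^{N+1}K)\to H(\m^NK)$ is zero.

The projection $\m^NK\to\m^NK/\m^{N+1}K$ is then injective on homology. Its target is a complex of $k$-vector spaces with zero differential, so it is a split monomorphism in $D^b(\operatorname{mod}S)$. Its composite with $w_i\colon\m^N\to\m^NK$ vanishes. Therefore $(w_i)_{\m^N}=0$. Clearly also $(w_i)_k=0$.

Set $U=\m\oplus\m^2\oplus\dots\oplus\m^N$. The inclusions $\m^i\subseteq\m^{i-1}$ give an exact sequence
\[
0\to U\xrightarrow{\ \iota\ }S\oplus U\to Z\to0,\qquad Z=\m^N\oplus\bigoplus_{i=0}^{N-1}\m^i/\m^{i+1},
\]
and $(w_1)_Z=(w_2)_Z=0$. Tensor the resulting triangle with $K$. As $(w_1)_Z=0$, there is $\sigma'\colon S\oplus U\rightsquigarrow U$ of type $0$ with $\iota\sigma'=w_1$. Then $\iota(\sigma'\iota-w_1)=0$, so $\sigma'\iota-w_1$ factors through $Z[-1]$ and is annihilated by $w_2$. Put $\sigma=w_2\sigma'$ and $w=w_1w_2$. We obtain $\iota\sigma=w_{S\oplus U}$ and $\sigma\iota=w_U$. In components with respect to $S\oplus U$, this gives
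\begin{align}\label{E:Components}
\iota_0\sigma_0=w_S,\qquad\iota_1\sigma_1=w_U,\qquad\sigma_0\iota_0+\sigma_1\iota_1=w_U.
\end{align}

\emph{Step 3: factoring $\varphi_U$.} Write $z=\sum g_ie_i$ with $g_i\in(\mathbf x)$. In the dg algebra $K\otimes K$, the element $z\otimes1-1\otimes z=\sum g_i(e_i\otimes1-1\otimes e_i)$ is a sum of products of boundaries with cycles. So it equals $d\eta$ for some $\eta$ of degree two. Subtracting the cycle $\mu(\eta)\otimes1$, we may assume $\mu(\eta)=0$. The finite sum $\epsilon=\exp(-\eta)$ is then a cycle of $C_z\otimes C_{-z}$ with $\mu(\epsilon)=1$.

By Lemma \ref{L:Periodic}(2), multiplication by $\varphi$ factors in $\cd$ as $U\otimes C_z\xrightarrow{\alpha}P\xrightarrow{b}U\otimes C_z$ with $P$ finite free. Set $a=(\alpha\otimes1)\circ(1\otimes\epsilon)\colon U\to P\otimes C_{-z}$. Then $a$ and $b$ are twisted morphisms of types $-z$ and $z$, and $ba=\varphi_U$. In the same way $b'a'=\varphi'_U$, through a finite free complex $P'$.

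\emph{Step 4: taking traces.} For a twisted endomorphism $g$ of $U$ of type $0$, put $\tau(g)=\tr(agb)$ and $\tau'(g)=\tr(a'gb')$. By \eqref{E:Cyclic},
\[
\varphi'\tau(gh)=\tr(agb'\,a'hb)=\tr(a'hb\,agb')=\varphi\,\tau'(hg).
\]
Using this twice, together with \eqref{E:Components}, we find
\[
\varphi'\tau(\sigma_1\iota_1)=\varphi\,\tau'(w_U)=\varphi'\tau(w_U).
\]
The last equation in \eqref{E:Components} now shows $\varphi'\tau(\sigma_0\iota_0)=0$. But $S$ is itself finite free, so \eqref{E:Cyclic} gives $\tau(\sigma_0\iota_0)=\tr(\iota_0b\,a\sigma_0)=\varphi w$.
\end{proof}

For the rest of this section, $\mathbf x$ is a minimal generating set of $\m$. Choose cycles $z_1,\dots,z_m$ representing a basis of $H_1(K)$. They lie in $\m K_1$. For $\theta\in\C^m$, put $z_\theta=\sum\theta_iz_i$. The next lemma follows an idea of Oppermann \cite{Opp}: deformation classes of a very general member of a family are invisible to a fixed object.

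\begin{lem}\label{L:Ghost}
Let $U$ and $G$ be finitely generated modules. There is $\theta\in\C^m$ such that all the morphisms $z_i\colon U\otimes C_{z_\theta}\to U\otimes C_{z_\theta}[1]$ are $G$-coghosts in $\cd_{sg}$.
\end{lem}
\begin{proof}
Fix a finitely generated module $M$. We show that the $z_i$ annihilate $\Hom_\cd^*(U\otimes C_{z_\theta},M)$ for all $\theta$ outside a countable union of hypersurfaces. By Lemma \ref{L:Periodic}(3), it then suffices to apply this to the countably many modules $\Omega^jG$.

Let $J$ be an injective resolution of $M$, and let $(W,\partial)=\Hom_S(U\otimes K,J)$. This complex lives in cohomological degrees $\ge0$. Each $H^j(W)$ is finitely generated and annihilated by $\m$, hence finite dimensional. By Lemma \ref{L:Periodic}(1), the group in question is the homology of
\[
\Big(\bigoplus\nolimits_jW^j,\ \partial_\theta=\partial+\sum\theta_i\zeta_i\Big),
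\]
where $\zeta_i$ is precomposition with $z_i$, up to sign. The $\zeta_i$ have degree $-1$ and anticommute with $\partial$. So they preserve the canonical truncations $\tau^{\le j}W$ and act as zero on $\tau^{\le j}W/\tau^{\le j-1}W$.

Regard the $\theta_i$ as variables. By the preceding sentence, $((\tau^{\le j}W)[\theta],\partial_\theta)$ is a complex of free $\C[\theta]$-modules with finitely generated homology. After inverting a non-zero polynomial $p_j$, its homology is free. As $\C[\theta,p_j^{-1}]$ has finite global dimension, the localized complex is homotopy equivalent to its homology. Thus, at a point where $p_j\ne0$, every homology class of $(\tau^{\le j}W,\partial_\theta)$ is the value of a cycle $v$ with coefficients in $\C[\theta,p_j^{-1}]$. Differentiating $\partial_\theta v=0$ gives
\[
\zeta_iv=-\partial_\theta\big(dv/d\theta_i\big),
\]
so $\zeta_i$ annihilates the class. Every cycle of $(W,\partial_\theta)$ lies in some $\tau^{\le j}W$. Hence any $\theta$ at which no $p_j$ vanishes will do.
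\end{proof}

\begin{thm}\label{T:Products}
Let $S$ be a local algebra with $r=\dim D_{sg}(S)$, and let $K$ be the Koszul complex on minimal generators of $\m$. Then $H_1(K)^{4r+8}=0$ in the algebra $H(K)$.
\end{thm}
\begin{proof}
Let $D_{sg}(S)=\langle G\rangle_{r+1}$ for a module $G$. Take $U$ from Proposition \ref{P:Trace}, and then $\theta$ from Lemma \ref{L:Ghost}. By Lemma \ref{L:Periodic}(4) and (F1), every product of $2r+2$ of the $z_i$ acts as zero on $U\otimes C_{z_\theta}$ in $\cd_{sg}$. Apply Proposition \ref{P:Trace} with two such products $\varphi,\varphi'$, taking each of $w_1,w_2$ to be a product of two of the $z_i$.
\end{proof}

\section{Preparation: growth of minimal models}\label{S:Models}
\noindent
Let $S$ be a singular local algebra, $n=\edim S$ and $\gamma=\curv S\ge1$. Write $\widehat S=Q/I$ with $Q=\C\llbracket x_1,\dots,x_n\rrbracket$. Reducing a minimal model of $\widehat S$ over $Q$ modulo the maximal ideal of $Q$ gives a free graded commutative dg algebra $k[Y]$. It has a finite set $Y_i$ of variables in each homological degree $i\ge1$; put $y_i=|Y_i|$.

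We recall from \cite[Section 7]{Avr} that $d(Y)\subseteq(Y)^2$, that $H(k[Y])\cong H(K)$ as algebras, and that $y_1=m$ is the minimal number of generators of $I$. Moreover,
\begin{align}\label{E:Poincare}
\sum_i\beta_i(k)t^i=(1+t)^n\,\frac{\prod_{i\text{ even}}(1+t^{i+1})^{y_i}}{\prod_{i\text{ odd}}(1-t^{i+1})^{y_i}}.
\end{align}
In particular, $y_i\le\beta_{i+1}(k)$. Let $W_i=k[Y]/(Y_{<i})$. The first lemma is a case of the mapping theorem of F\'elix \& Halperin \cite{FH}. We include a proof in our setting.

\begin{lem}\label{L:Mapping}
Every cycle of $W_i$ that lies in $(Y_{\ge i})^{n+1}$ is a boundary.
\end{lem}
\begin{proof}
Call a dg algebra $W=k[Y']$ with $d(Y')\subseteq(Y')^2$ \emph{good} if some quasi-isomorphism of dg algebras $W\to B$ vanishes on $(Y')^{n+1}$. Since $H_{>n}(K)=0$, truncation in degree $n$ shows that $k[Y]$ is good. It suffices to prove that $W/(v)$ is good whenever $W$ is good and $v$ is a variable of lowest degree.

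Adjoin a variable $t$ with $dt=v$. In characteristic zero, $W[t]\to W/(v)$ is a surjective quasi-isomorphism, and it has a dg algebra section $\sigma$. We claim that $\sigma(u)\in(Y')W[t]$ for every variable $u$. Write $\sigma(u)\equiv\lambda t^j$ modulo $(Y')$, with $\lambda\in k$ and $j\geq1$. Then $d\sigma(u)\equiv\lambda jvt^{j-1}$ modulo $(Y')^2$. By induction on the degree, $d\sigma(u)=\sigma(du)\in(Y')^2W[t]$. Hence $\lambda=0$, as claimed. The composite $W/(v)\to W[t]\to B\otimes_WW[t]$ now shows that $W/(v)$ is good.
\end{proof}

The next two statements are a quantitative form of the counting method in \cite{FHT} and \cite[Section 8.2]{Avr}.

\begin{lem}\label{L:Count}
Let $q\geq1$. Assume that $y_i\ge2q$ and that all products of $q$ variables from $Y_i$ are boundaries in $W_i$. Then $y_{li+1}\ge(y_i/4q)^l$ for some $2\le l\le q$.
\end{lem}
\begin{proof}
Let $a_t$ be the number of non-zero monomials of length $t$ in $k[Y_i]$. For $1\le t\le q$, we have $a_t/a_{t-1}\ge(y_i-t+1)/t\ge y_i/2q$.

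Set all variables of degree $>i$ to zero. This maps the boundaries of $W_i$ into the ideal of $k[Y_i]$ generated by the images of $d(Y_{li+1})$ for $l\ge2$, which are forms of length $l$. So $a_q\le\sum_{l=2}^qy_{li+1}a_{q-l}$, and therefore $1\le\sum_{l=2}^qy_{li+1}(2q/y_i)^l$. Some summand is at least $2^{-l}$.
\end{proof}

\begin{cor}\label{C:Quadratic}
We have $y_i\le16(n+1)^2\gamma^{i+1}$ for all $i$.
\end{cor}
\begin{proof}
Put $q=n+1$ and $u_i=y_i/(4q)^2$. Suppose $u_i\ge\lambda^{i+1}$ with $\lambda>\gamma$. Lemmas \ref{L:Mapping} and \ref{L:Count} give an $l\ge2$ with $u_{li+1}\ge u_i^l\ge\lambda^{li+2}$. Iterating, we get $\beta_{j+1}(k)\ge y_j\ge\lambda^{j+1}$ for infinitely many $j$. This contradicts the definition of $\gamma$.
\end{proof}

We need to know that, for bounded $\gamma$, the number $y_3$ is of smaller order than $n^2$.

\begin{prop}\label{P:Euler}
Put $p=2(n+1)$ and let $A\ge1$. If $y_3\ge p^2/A$, then $p\le\exp(72A^2\gamma^8)$.
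\end{prop}
\begin{proof}
Put $B=12A^2\gamma^8$, so that the claim is $p\le e^{6B}$. We may assume $p\ge4B$. Write $y=y_3$ and $y'=y_7$. Corollary \ref{C:Quadratic} gives $y_j\le4p^2\gamma^{j+1}$ for all $j$. Hence
\begin{align}\label{E:Delta}
\delta:=p(y+2y')/y^2\le B/p\le1/4.
\end{align}

For degree reasons, $d(Y_7)$ lies in the span of $Y_3\cdot Y_3$ in $W_3$. So the exterior algebra $\Lambda=k[Y_3,Y_7]$ is a dg subalgebra of $W_3$. Give $Y_3$ weight $1$ and $Y_7$ weight $2$. The part $\Lambda_q$ of weight $q$ is a subcomplex. We estimate $\dim H(\Lambda_p)$ in two ways.

\emph{Lower bound.} The differential lowers the number of factors from $Y_7$ by one. The Euler characteristics $\chi_q$ of $\Lambda_q$ for this grading satisfy $\sum\chi_qt^q=(1+t)^y(1-t^2)^{y'}$. Taking the logarithmic derivative gives
\[
(q+1)\chi_{q+1}=y\chi_q-(y+2y'-q+1)\chi_{q-1}.
\]
For $a_q=q!\,\chi_q/y^q$, this reads $a_0=a_1=1$ and
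\[
a_{q+1}=a_q-\frac{q(y+2y'-q+1)}{y^2}\,a_{q-1}.
\]
If $q\le p$ and $a_q\ge(1-2\delta)a_{q-1}>0$, then $a_{q+1}\ge a_q-\delta a_{q-1}\ge(1-2\delta)a_q$. By induction and \eqref{E:Delta}, $a_p\ge(1-2\delta)^p\ge e^{-4\delta p}\ge e^{-4B}$. Thus
\begin{align}\label{E:Lower}
\dim H(\Lambda_p)\ge e^{-4B}\,y^p/p!.
\end{align}

\emph{Upper bound.} Let $\pi\colon W_3\to\Lambda$ be the algebra map that annihilates the variables $v\notin Y_3\cup Y_7$. Let $N\subseteq\Lambda$ be the ideal generated by the weight components of the elements $\pi(dv)$, for these $v$. By the Leibniz rule, $\pi(dW_3)\subseteq d\Lambda+N$. Every monomial in $\Lambda_p$ has at least $n+1$ factors. By Lemma \ref{L:Mapping}, every cycle of $\Lambda_p$ is a boundary in $W_3$, and so lies in $d\Lambda_p+N_p$. Therefore $\dim H(\Lambda_p)\le\dim N_p$.

Let $\nu_w$ be the number of non-zero generators of weight $w$ in the above list. We have $\nu_w=0$ for $w\le2$, since $dv$ is decomposable and $v\notin Y_7$. A variable $v\in Y_j$ can contribute to $\nu_w$ only if $3w\le j-1\le7w/2$. For $w\ge3$ there are at most $w$ such $j$, and they satisfy $j+1\le5w$. Hence $\nu_w\le4p^2(2\gamma^5)^w$. Also, for $q\le p$,
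\[
\dim\Lambda_q\le\sum_b\frac{(y')^b}{b!}\frac{y^{q-2b}}{(q-2b)!}\le\frac{y^q}{q!}\,e^{y'q^2/y^2}\le e^B\,\frac{y^p}{p!}\Big(\frac py\Big)^{p-q}.
\]
Now $p/y\le A/p$ and $2A\gamma^5/p\le1/2$. Summing $\nu_w\dim\Lambda_{p-w}$ over $w$ gives
\begin{align}\label{E:Upper}
\dim H(\Lambda_p)\le e^B\frac{y^p}{p!}\cdot4p^2\sum_{w\ge3}\Big(\frac{2A\gamma^5}{p}\Big)^w\le e^B\frac{y^p}{p!}\cdot\frac{64A^3\gamma^{15}}{p}.
\end{align}
As $64A^3\gamma^{15}\le B^2\le e^B$, comparing \eqref{E:Lower} and \eqref{E:Upper} yields $p\le e^{6B}$.
\end{proof}

\section{Proof of Theorems \ref{T:Main} and \ref{T:Bound}}\label{S:Proof}
\noindent
The last ingredient says that few equations in many variables, with a small singular locus, define a complete intersection. Results of this kind go back to Faltings \cite{Fal}. We prove a version without any reducedness or unmixedness hypothesis.

\begin{prop}\label{P:Faltings}
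Let $S=Q/I$, where $Q=\C\llbracket x_1,\dots,x_n\rrbracket$ and $I$ is minimally generated by $f_1,\dots,f_m$. Assume that $S$ is not a complete intersection, and put $e=\dim\Sing S$. Then $n\le3m+e$.
\end{prop}
\begin{proof}
Suppose $n>3m+e$. We repeatedly use Serre's inequality \cite{Ser}: non-empty closed subsets $Z,Z'\subseteq\Spec Q$ satisfy $\dim(Z\cap Z')\ge\dim Z+\dim Z'-n$.

Two components of $X=\Spec S$ would meet inside $\Sing S$ in dimension at least $n-2m>e$. So $X$ is irreducible. Its dimension is $d=n-c>e$, where $1\le c<m$. On the regular locus $X^\circ$, the $f_i$ define a surjection $\mathcal O^m\to I/I^2$ onto a vector bundle of rank $c$. Its kernels $H_y$, for $y\in X^\circ$, define a morphism to the Grassmannian $\mathrm{Gr}$ of $(m-c)$-dimensional subspaces of $\C^m$. Let $\Gamma\subseteq X\times\mathrm{Gr}$ be the closure of the graph. Its fibre $\Gamma_0$ over the closed point of $X$ is non-empty.

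\emph{Case 1: $\Gamma_0$ has two distinct closed points $H,H'$.} Choose $u\in H$ and a linear form $\lambda$ with $\lambda(H')=0$ and $\lambda(u)=1$. Let $\Gamma_1\subseteq X\times\mathbb P^{m-1}$ be the image of the bundle of lines in the tautological subbundle over $\Gamma$. It is closed and irreducible, and its generic fibre over $X$ has dimension $m-c-1$. By the dimension formula, it has dimension $d+m-c-1$ at its closed point $(\m,[u])$. Hence
\[
Z_u=\Gamma_1\cap(X\times\{[u]\})\subseteq X
\]
has dimension at least $d-c$. For $y\in Z_u\cap X^\circ$, we have $u\in H_y$.

The same argument applies to the annihilator of the tautological subbundle. It gives a closed set $Z_\lambda\subseteq X$ of dimension at least $d-(m-c)$, with $\lambda(H_y)=0$ for $y\in Z_\lambda\cap X^\circ$. Since $\lambda(u)=1$, we have $Z_u\cap Z_\lambda\subseteq\Sing S$. This is impossible, because
\[
\dim(Z_u\cap Z_\lambda)\ge2d-m-n=n-2c-m>e.
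\]

\emph{Case 2: $\Gamma_0$ is a single point $H$.} After reordering, the first $c$ basis vectors span a complement of $H$. This is an open condition on $\Gamma$. As $\Gamma$ is proper over the local scheme $X$, it holds on all of $\Gamma$. Thus $I'=(f_1,\dots,f_c)$ agrees with $I$ at every point of $X^\circ$.

Every component of $V(I')$ has dimension at least $d$, and $X$ is one of them. Another component would meet $X$ in dimension at least $n-2c>e$, hence in a point of $X^\circ$. This cannot happen, as $I'=I$ there. So $I'$ is a complete intersection ideal with a single minimal prime, and is therefore primary. It agrees with $I$ at that prime. Hence $I'=I$, contradicting $c<m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Bound}]
We use the notation of Section \ref{S:Models} and put $s=4r+8$. Suppose that $n$ exceeds the bound \eqref{E:Bound}. By excellence, $\Sing\widehat S$ and $\Sing S$ have the same dimension. So Lemma \ref{L:Sing} and Proposition \ref{P:Faltings} give $n\le3m+r+1$. In view of the size of $n$, this implies
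\begin{align}\label{E:Large}
n+1\le4m\qquad\text{and}\qquad m>2^{14}s^3\gamma^5.
\end{align}
By Theorem \ref{T:Products}, all products of $s$ variables from $Y_1$ are boundaries in $W_1=k[Y]$. Lemma \ref{L:Count} and Corollary \ref{C:Quadratic} yield an $l\ge2$ with
\[
(m/4s)^l\le y_{l+1}\le256\,m^2\gamma^{l+2}.
\]
If $l\ge3$, then $(m/4s\gamma)^3\le(m/4s\gamma)^l\le256\,m^2\gamma^2$, which contradicts \eqref{E:Large}. So $l=2$. With $p=2(n+1)\le8m$, we get
\[
y_3\ge(m/4s)^2\ge p^2/A,\qquad\text{where } A=(32s)^2=2^{14}(r+2)^2.
\]
Proposition \ref{P:Euler} now gives $p\le\exp(72\cdot2^{28}(r+2)^4\gamma^8)$. This contradicts our assumption on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
The implication (a)$\Rightarrow$(b) follows from \eqref{E:Knoerrer}, and (b)$\Rightarrow$(c) is clear.

Assume (c). By Lemmas \ref{L:Generator} and \ref{L:Invariance}, the algebras $S$ with $D_{sg}(S)\cong D_{sg}(R)$ have the same finite $r=\dim D_{sg}(S)$ and bounded curvature. By Theorem \ref{T:Bound}, those of large embedding dimension are complete intersections. For a complete intersection, $H(K)$ is the exterior algebra on $H_1(K)$, cf.~\cite{Avr}. So the codimension is less than $4r+8$ by Theorem \ref{T:Products}. Consequently, two complete intersections $S,S'$ of different Krull dimensions $d,d'$ occur.

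We conclude by the Serre functor argument of \cite{K2}. By \cite{Buc}, $D_{sg}(S)$ is the stable category of maximal Cohen--Macaulay modules. The objects with finite dimensional endomorphism algebra are those that are locally free on the punctured spectrum. They form a subcategory that contains $k$ and has Serre functor $[d-1]$, by \cite{Aus}. The equivalence $D_{sg}(S)\cong D_{sg}(S')$ preserves these subcategories. Uniqueness of Serre functors gives $k[d-d']\cong k$ in $D_{sg}(S)$.

Hence $k$ has bounded Betti numbers over $S$, and $S$ is a hypersurface by \eqref{E:Poincare}. Then $[2]\cong\mathrm{id}$ on $D_{sg}(S)\cong D_{sg}(R)$, by \cite{Eis}. So $k$ also has bounded Betti numbers over $R$, and $R$ is a hypersurface by \eqref{E:Poincare}.
\end{proof}

\section{Appendix: Multiplicities of isolated singularities}
\noindent
We prove Theorem \ref{T:Mult}. The idea is that the elements of $\m_S$ act on the fixed category $D_{sg}(R)$ as nilpotent natural transformations. We bound their order of nilpotence in terms of $R$, and then apply Proposition \ref{P:Trace} to a minimal reduction of $\m_S$.

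The first lemma is an instance of the $\Delta$-method of Bergen \& Passman \cite{BP}.

\begin{lem}\label{L:Prime}
Let $L=\bigoplus_{i\ge1}L^i$ be a graded Lie superalgebra over $\C$ with all $L^i$ finite dimensional. Assume that no non-zero element of odd degree commutes with $L^{\ge N}$ for any $N$. Then products of non-zero graded ideals of its enveloping algebra are non-zero.
\end{lem}
\begin{proof}
Suppose $JJ'=0$ for non-zero graded ideals $J,J'$. The associated graded algebra $O$ of the Poincar\'e--Birkhoff--Witt filtration is free graded commutative on a homogeneous basis of $L$. We call the basis elements variables. Fix $0\ne a\in\gr J$. Let $\mathcal P$ be the space of all $f\in O$ for which there is an $N$ with
\[
a\cdot\ad(l_1)\cdots\ad(l_t)f=0\qquad\text{for all }t\ge0\text{ and }l_i\in L^{\ge N}.
\]
It contains $\gr J'\ne0$. We claim that $\mathcal P$ is stable under the derivatives $\partial_u$ with respect to odd variables $u$. Then $\mathcal P$ contains a non-zero polynomial in the even variables. This is not a zero divisor, which is a contradiction.

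Take $f\in\mathcal P$, and enlarge $N$ beyond the degrees of all variables in $a$ and $f$. For homogeneous $l\in L^{\ge N}$, write
\[
\ad(l)f=\sum\nolimits_vv\,f_v,\qquad f_v=\sum\nolimits_uv^*([l,u])\,\partial_uf.
\]
Here $v$ runs through finitely many variables, of degrees strictly between $N$ and some $N'$, and $v^*$ is the coordinate dual to $v$. Let $D$ be a product of operators $\ad(l_i)$ with homogeneous $l_i\in L^{\ge N'}$. Neither $a$ nor $Df_v$ nor the terms of $D(vf_v)$ other than $\pm vDf_v$ involve variables of degrees between $N$ and $N'$. So the coefficient of $v$ in $a\cdot D\ad(l)f=0$ is, up to sign, $a\cdot Df_v$. Thus $f_v\in\mathcal P$.

By hypothesis, the common kernel of the linear forms $u\mapsto v^*([l,u])$ on $L^{<N}$ lies in even degrees. So these forms span a space containing the coordinates dual to the odd variables. This proves the claim.
\end{proof}

\begin{prop}\label{P:Centre}
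Let $R$ be a singular complete local algebra with an isolated singularity. There is an integer $N$ with the following property. If $c$ is a natural endomorphism of the identity of $D_{sg}(R)$ that commutes with the shift, and $c_k$ is nilpotent, then $c^N=0$.
\end{prop}
\begin{proof}
The algebra $E=\Ext_R^*(k,k)$ is the enveloping algebra of the homotopy Lie algebra $\pi$ of $R$ \cite[Section 10]{Avr}. The elements of $\pi^{\ge2}$ that commute with all elements of sufficiently large degree lie in its radical. This radical is finite dimensional by \cite{FHJLT}, cf.~\cite[Section 2]{Bri}. So, for some $q\ge2$, Lemma \ref{L:Prime} applies to $L=\pi^{\mathrm{even}}\oplus\pi^{\mathrm{odd},\ge q}$. Let $A\subseteq E$ be the enveloping algebra of $L$.

As a left $A$-module, $E$ is free on the ordered square-free monomials in a homogeneous basis of $\pi^{\mathrm{odd},<q}$. Let $h$ be their number. List them by increasing length and, for equal length, by decreasing degree. Let $F_t$ be the $A$-span of the first $t$ of them. The graded commutator of an element of $L$ with the $t$-th monomial involves only shorter monomials, and monomials of the same length and larger degree. Hence each $F_t$ is an $A$-subbimodule, and graded subbimodules of $F_t/F_{t-1}$ correspond to graded ideals of $A$.

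By (F3), $E$ is a subalgebra of $\bigoplus_i\Hom_{D_{sg}(R)}(k,k[i])$. In the latter algebra, $c_k$ is central. By (F2), it comes from a morphism $k\to\Omega^ak[a]$ in the derived category. Every element of $E^{\ge a}$ factors through the canonical morphism $k\to\Omega^ak[a]$. So $c_kE^{\ge a}\subseteq E^{\ge a}$, and the $M_i=c_k^iE^{\ge a}$ form a descending chain of graded ideals of $E$ that reaches zero.

We claim $M_h=0$. Let $T_i$ be the set of $t$ for which $M_i\cap F_t\not\subseteq F_{t-1}$. These sets decrease, so $T_i=T_{i+1}$ for some $i\le h$. For $t\in T_i$, let $J_t\subseteq A$ be the non-zero ideal given by the image of $M_{i+1}\cap F_t$ in $F_t/F_{t-1}$. Then
\[
J_t(M_i\cap F_t)\subseteq M_{i+1}+(M_i\cap F_{t-1}).
\]
So the product $J$ of the $J_t$, in increasing order, satisfies $JM_i\subseteq M_{i+1}$. As $c_k$ is central, $J^jM_i\subseteq M_{i+j}=0$ for large $j$. Lemma \ref{L:Prime} and the freeness of $E$ over $A$ force $M_i=0$. This proves the claim.

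By (F2), there is $j\ge a$ such that the action of $c^h$ on $M=\Omega^jk$ comes from a module endomorphism $\psi$. For $i\ge0$ we have $\Ext^i_R(M,k)=E^{i+j}$. So the claim and (F3) show that $\psi$ is a $k$-coghost in $D^b(\operatorname{mod}R)$.

Let $K$ be the Koszul complex on $n=\edim R$ generators of $\m_R$. The homology of $M\otimes K$ consists of $k$-vector spaces in degrees $0,\dots,n$, so $M\otimes K\in\langle k\rangle_{n+1}$. By (F1), the composite of $\psi^{n+1}$ with $M\to M\otimes K$ vanishes. In $D_{sg}(R)$ the latter morphism is a shift of $k\to k\otimes K$, which is a split monomorphism. Thus $c_k^{h(n+1)}=0$.

Finally, $k$ generates $D_{sg}(R)$ as a thick subcategory \cite[Proposition A.2]{KMV}. By Lemma \ref{L:Generator}, $D_{sg}(R)=\langle k\rangle_g$ for some $g$. By naturality, $c^{h(n+1)}$ is a $k$-coghost on every object. So (F1) shows that $N=gh(n+1)$ works, and this number depends only on $R$.
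\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Mult}]
The embedding dimension of $S$ is bounded by Theorem \ref{T:Main}. Take $N$ as in Proposition \ref{P:Centre}, and let $x\in\m_S$. Since the residue field generates $D_{sg}(S)$, multiplication by $x$ is nilpotent on every object. Transporting it to $D_{sg}(R)$, we see that $x^N$ annihilates $D_{sg}(S)$.

Let $K$ be the Koszul complex on a system of parameters generating a minimal reduction $\q$ of $\m_S$. Apply Proposition \ref{P:Trace} with $z=0$, $\varphi=\varphi'=x^N$ and $w_1=w_2=x$. This gives $x^{2N+2}=0$ in $H_0(K)=S/\q$, for every $x\in\m_S$. Therefore the multiplicity satisfies
\[
e(S)=e(\q)\le\dim_kS/\q\le(2N+2)^{\edim S}.
\]
The last assertion follows from a theorem of Srinivas \& Trivedi \cite{ST}: Cohen--Macaulay local rings of given dimension and multiplicity have only finitely many Hilbert functions.
\end{proof}

\end{document}
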